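\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lead}{lead}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fq}{\mathbb F_q}
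\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}[1]{[\![#1]\!]}

\title[Irreducible representations of maximal dimension]{Irreducible admissible representations of $\GL_2(F)$\\ of maximal Gelfand--Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime and $F\neq\Qp$ any finite extension of $\Qp$. We show that $\GL_2(F)$ has absolutely irreducible admissible mod $p$ representations which are injective over the maximal compact subgroup modulo the centre, and so have Gelfand--Kirillov dimension $3[F:\Qp]$. In fact almost every supersingular injective envelope of Breuil--Pa\v{s}k\=unas type is irreducible. We deduce that finitely generated admissible representations can have infinite length, contrary to a conjecture of Emerton; that the admissible representations with a given central character admit no block decomposition; and that the Dospinescu--Schraen conjecture on infinitesimal characters fails for unitary Banach representations of $\GL_2(F)$. One ingredient is a rank theorem for mod $p$ Iwasawa algebras of simple $p$-adic Lie groups, which also answers a question of Ardakov and Brown on their two-sided ideals.
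\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be an extension of $\Qp$ of degree $d$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\Fq$. For $F=\Qp$, the mod $p$ and $p$-adic representations of $\GL_2(F)$ have four basic finiteness properties.
\begin{enumerate}
\item Irreducible admissible mod $p$ representations have Gelfand--Kirillov dimension at most $d$, the dimension of the flag variety.
\item Finitely generated admissible mod $p$ representations have finite length \cite[Thm.~2.3.8]{Em}.
\item Locally admissible representations decompose into blocks, each with finitely many irreducible objects \cite{Pa14}.
\item Absolutely irreducible admissible unitary Banach representations have an infinitesimal character \cite{Do,CDP}.
\end{enumerate}
These properties are closely tied to the $p$-adic Langlands correspondence, and one would like to know which of them hold beyond $\GL_2(\Qp)$. For general reductive groups, (2) is part of Emerton's conjecture \cite[Conj.~2.3.7]{Em}, and (4) is part of a conjecture of Dospinescu and Schraen \cite{DS}. We prove that all four fail for every $F\ne\Qp$.

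\subsection*{Previous results}
For $F\neq\Qp$, Pa\v{s}k\=unas \cite{Pa04} and Breuil--Pa\v{s}k\=unas \cite{BP} constructed many supersingular representations inside injective envelopes of representations of $\GL_2(\cO)$. The construction does not determine their size. Supersingular representations are not finitely presented (Schraen \cite{Sch}, Wu \cite{Wu}), and irreducible representations need not be admissible (Le \cite{Le}; see \cite{LS,Hua} for the latest results).

The known results on the size of \emph{admissible} representations all point towards (1) and (2). Under genericity hypotheses, representations in the cohomology of Shimura curves have dimension $d$ \cite{BHHMS}. For $p>2$, Banach representations with an infinitesimal character have dimension at most $d$ (Sorgdrager \cite{So}). Again for $p>2$, infinite-dimensional admissible representations with a central character which satisfy a Casimir annihilation condition have dimension $d$ (Zhao \cite{Zh}) and finite length (Dotto--Le--Le Hung--Morra \cite{DLLM}). To my knowledge no counterexample to (1) or (2) was known. Fu \cite{Fu} disproved the Dospinescu--Schraen conjecture for the units of the quaternion algebra over $\Qp$. His method uses compactness modulo the centre, and he asks whether the conjecture holds for quasi-split groups.

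\subsection*{Notation}
Let $k$ be a finite field of characteristic $p$, and put
\[
G=\GL_2(F)/\varpi^{\mathbb Z}(1+\varpi\cO).
\]
The centre of $G$ is $Z=\Fq^\times$. Let $K\supset I\supset I_1$ be the images of $\GL_2(\cO)$, of the upper Iwahori subgroup and of its pro-$p$ radical. Let $N=\langle I,\Pi\rangle$, where $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. Then $\Pi^2=1$, $[K:I]=q+1$, $[N:I]=2$, and $G=K*_IN$.

Fix $\zeta:Z\to k^\times$. Representations of $G,K,I,N$ in characteristic $p$ are smooth, with $Z$ acting by $\zeta$. Up to a twist and a quadratic extension of $k$, this covers all central characters of $\GL_2(F)$. We write $\Dim$ for Gelfand--Kirillov dimension; it is at most $\dim G=3d$.

A representation $V$ of $G$ is \emph{$K$-injective} if it is admissible and $V|_K$ is injective. An admissible $V$ has \emph{supersingular socle} if no irreducible subrepresentation of $V\otimes\bar k$ is a subquotient of a principal series. Let $\fn$ be the augmentation ideal of $k\br{I_1}$, and let $V[j]$ be the subspace killed by $\fn^j$. For admissible $V$ these subspaces are finite-dimensional, $N$-stable, and exhaust $V$.

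For $\psi\in\Aut_I(V)$, let $V_\psi$ be the representation of $G$ on the same space in which $K$ acts as before and $\Pi$ acts by $\Pi_\psi=\psi\Pi\psi^{-1}$.

\subsection*{New results}
In Theorems \ref{A}--\ref{C} we assume $F\neq\Qp$. There is no condition on $p$ or on ramification.

\begin{mainthm}\label{A}
There is an absolutely irreducible $K$-injective representation of $G$ over $k$. It has Gelfand--Kirillov dimension $3d$.

More precisely, let $\Omega\ne0$ be any $K$-injective representation with supersingular socle, and let $j_0\ge1$. Then $\Omega_\psi$ is absolutely irreducible for Haar-almost every $\psi$ in the profinite group of $I$-automorphisms of $\Omega$ fixing $\Omega[j_0]$ pointwise.
\end{mainthm}

\begin{mainthm}\label{B}
Every admissible representation of $G$ embeds in an admissible representation $E$ which is generated by one vector and has $\End_G(E)=k$. Consequently:
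\begin{enumerate}
\item[(a)] there are finitely generated admissible representations of infinite length;
\item[(b)] the category of admissible, or of locally admissible, representations with central character $\zeta$ has centre $k$. In particular it is not a product of two non-zero categories.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{C}
Over every finite extension $\mathbb L$ of $\Qp$, the group $\PGL_2(F)$ has an absolutely irreducible admissible unitary Banach representation whose restriction to some compact open subgroup $H$ is $\mathcal C(H,\mathbb L)^{\oplus r}$, $r\ge 1$. Its locally analytic vectors have infinite length and no infinitesimal character.
\end{mainthm}

The proofs use the following general theorem.

\begin{mainthm}\label{D}
Let $H$ be a uniform pro-$p$ group whose $\Qp$-Lie algebra is simple and non-abelian, and let $k$ be any field of characteristic $p$. For every finitely generated $k\br H$-module $P$ and every $\varepsilon>0$ there is a constant $C$ such that
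\[
\dim\Hom_H(P,X)\le(\rank P+\varepsilon)\dim X+C\dim X_H
\]
for all finite-dimensional smooth representations $X$ of $H$. In particular, every non-zero two-sided ideal of $k\br H$ has finite codimension.
\end{mainthm}

The last assertion answers a question of Ardakov and Brown \cite{AB1}. Ardakov, Wei and Zhang \cite{AWZ} ruled out proper non-zero reflexive ideals for groups of Chevalley type, under restrictions on $p$, and settled the case of $\mathrm{SL}_2(\mathbb Z_p)$. For $X=k[H/H^{p^i}]$ the inequality goes back to Harris \cite{Ha}; Marshall \cite{Ma} treated other permutation modules for products of copies of $\mathrm{SL}_2(\mathbb Z_p)$.

\subsection*{Method}
A proper subrepresentation $\pi\subset\Omega_\psi$ has finite-dimensional $K$-stable truncations $\pi_L$, which contain $N$-stable subspaces $\pi_L^\circ$. Let $r>0$ be the normalized rank of $\Omega/\pi$. By Theorem \ref{D} there are at most about $|k|^{r\dim\pi_L/(q+1)}$ candidates for $\pi_L$, and each is compatible with a random $\psi$ with probability at most about $|k|^{-r\dim\pi^\circ_L/2}$ (\S\ref{s:random}). For supersingular $\pi$ and $d\ge2$ the second exponent wins (\S\ref{s:euler}). This is the only place where $F\ne\Qp$ is used.

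The gluing of injective envelopes, a doubling trick that handles $p=2$, and the lifting to characteristic zero come from \cite{Pa04,BP,Pa14}. The combination of commutators with Moore determinants in \S\ref{s:rank} is inspired by \cite{AWZ,Ar}.

\section{Proof of Theorem \ref{D}}\label{s:rank}

In this section $H$, $k$ and $P$ are as in Theorem \ref{D}. Write $H=\exp\fh$, with $\fh$ a lattice in the Lie algebra $\fg$. We use the standard theory of uniform groups \cite[Ch.~4, 7, 9]{DDMS}. For an open subgroup $H'\subset H$, an \emph{$H'$-module} means a finite-dimensional smooth representation.

\subsection{Densities}
For a non-zero $H'$-module $X$ put
\[
\theta(X)=\frac{\dim\Hom_{H'}(P,X)}{[H:H']\dim X},
\]
and write $\theta(H')$ for the value on the trivial module. Induction does not change $\theta$. By left exactness, $\theta(X)$ is at most the average of $\theta$ over the pieces of any filtration of $X$, weighted by dimension. As $H'$ is pro-$p$, it follows that
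\begin{equation}\label{mono}
\theta(X\otimes W)\le\theta(W)\le\theta(H'),\qquad \theta(H'')\le\theta(H')\ \text{ for }H''\subset H'.
\end{equation}

A sequence $(X_i)$ of non-zero $H'$-modules is \emph{diffuse} if $\dim (X_i)_{H'}=o(\dim X_i)$. Equivalently, $X_i$ is generated by $o(\dim X_i)$ elements. Then $\dim X_i/\mathfrak jX_i=o(\dim X_i)$ for every open ideal $\mathfrak j$, and the sequence stays diffuse on open subgroups. For a non-empty family $\cD$ of diffuse sequences and a non-zero $H'$-module $W$, put
\[
\Theta_\cD(W)=\sup_{(X_i)\in\cD}\ \limsup_i\theta(X_i\otimes W).
\]
For a homomorphism $\lambda:H'\to\Fp$, let $W_\lambda$ be the module $g\mapsto\left(\begin{smallmatrix}1&\lambda(g)\\0&1\end{smallmatrix}\right)$.

\begin{lem}\label{descent}
Let $\Phi$ be a set of non-zero homomorphisms $H'\to\Fp$. Suppose that for every $W$ there is $\lambda\in\Phi$ with $\Theta_\cD(W\otimes W_\lambda)\ge\Theta_\cD(W)$. Then $\Theta_\cD(k[H'/\ker\lambda])\ge\Theta_\cD(k)$ for some $\lambda\in\Phi$.
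\end{lem}

\begin{proof}
The set $\Phi$ is finite. Iterating the hypothesis gives a tensor product $W$ of modules $W_\lambda$, with $\Theta_\cD(W)\ge\Theta_\cD(k)$, in which some $\lambda$ occurs $p-1$ times. Dropping the other factors does not decrease $\Theta_\cD$. The module $W_\lambda^{\otimes(p-1)}$ has the quotient $\Sym^{p-1}W_\lambda\cong k[H'/\ker\lambda]$, and the kernel is filtered by trivial modules. Apply the averaging inequality.
\end{proof}

\subsection{The commutator lemma}
Let $U=\exp\fl$ be a uniform open normal subgroup of $H'$. Put $U_n=\exp(p^n\fl)$ and $\bar\fl=\fl/p\fl\cong U_n/U_{n+1}$. Let $\fm$ be the augmentation ideal of $k\br U$, so that $\gr k\br U=\Sym(\bar\fl\otimes k)$. For an $H'$-module $X$ put $X^j=\fm^jX$, with $X^j=X$ for $j\le0$. For $w\ge1$ define the $H'$-module
\[
V_w(X)=\bigoplus_{j\in\mathbb Z}X^j/X^{j+w}.
\]
It has dimension $w\dim X$, and
\begin{equation}\label{coinv}
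\dim V_w(X)_U\le\dim X+w\dim X_U.
\end{equation}

Let $n\ge w$, and let $u\in U_n$ have class $x\in\bar\fl$. Then $u-1\in\fm^{p^n}$ induces an operator $x^{(n)}$ on $V_w(X)$ which shifts $j$ by $p^n$. Since $2p^n\ge p^n+w$, this operator depends only on $x$ and is additive in $x$. We have
\[
x^{(n+1)}=(x^{(n)})^p,\qquad gx^{(n)}g^{-1}=(gx)^{(n)}\quad(g\in H').
\]
These operators commute with each other, because $[U_n,U_n]\subset U_{2n+1}$.

Now let $X_w$ be $H'$-modules indexed by an infinite set of integers $w$, and let $\fa\subset\bar\fl$ be an $H'$-stable subspace. Put
\[
V_w=V_w(X_w),\qquad V'_w=\sum_{x\in\fa}x^{(w)}V_w,\qquad \bar V_w=V_w/V'_w,
\]
and abbreviate $o(\dim V_w)$ to $o$. Fix an $H'$-module $W$, and put $\kappa(X)=\dim\Hom_{H'}(P,X\otimes W)$.

\begin{lem}\label{core}
Let $\gamma\in\fg$ be such that $c(g)=\gamma-g\gamma$ lies in $\fl$ for all $g\in H'$. Suppose that the images of the $c(g)$ in $\bar\fl/\fa$ are $H'$-invariant and span a subspace $\fc\neq0$, so that $c$ induces a homomorphism $\bar c:H'\to\fc$. Assume, for some $\vartheta\in\mathbb R$, that
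\begin{enumerate}
\item[(a)] $w\kappa(X_w)=\vartheta\dim V_w+o$, \ $\kappa(\bar V_w)\le\vartheta\dim\bar V_w+o$, \ $\kappa(V'_w)\le\vartheta\dim V'_w+o$;
\item[(b)] for each non-zero $x\in\fc$, the cokernel of $x^{(w)}$ on $\bar V_w$ has dimension $o$.
\end{enumerate}
Then $\kappa(\bar V_w\otimes W_\lambda)=2\vartheta\dim\bar V_w+o$ whenever $\lambda=\ell\circ\bar c$ with $\ell\in\fc^*$.
\end{lem}

\begin{proof}
A presentation of $P\otimes W^*$ gives a matrix $a$ over $k\br{H'}$ such that $\kappa(Y)$ is the dimension of the kernel of $a_Y:Y^{\oplus r}\to Y^{\oplus s}$, for all $Y$. Let $\partial_\lambda$ be the continuous linear map with $\partial_\lambda g=\lambda(g)g$. On $Y\otimes W_\lambda$ the matrix $a$ acts by $\left(\begin{smallmatrix}a&\partial_\lambda a\\0&a\end{smallmatrix}\right)$. Hence $2\kappa(\bar V_w)-\kappa(\bar V_w\otimes W_\lambda)$ is the rank of the map
\[
\delta_\lambda:\ker a_{\bar V_w}\to\coker a_{\bar V_w}
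\]
induced by $\partial_\lambda a$.

Write $X=X_w$. Let $A_w\subset V_w^{\oplus r}$ be the sum over $j$ of the images of $\ker a_X\cap (X^j)^{\oplus r}$ in the $j$-th summands. Define $B_w\subset V_w^{\oplus s}$ in the same way from the image of $a_X$. Then
\[
A_w\subset\ker a_{V_w},\quad \dim A_w=w\kappa(X),\quad B_w\supset aV_w^{\oplus r},\quad\dim B_w=w\rank a_X.
\]
By (a), all terms in
\[
w\kappa(X)\le\kappa(V_w)\le\kappa(V_w')+\kappa(\bar V_w)\le\vartheta\dim V_w+o
\]
agree up to $o$. It follows that $\kappa(\bar V_w)=\vartheta\dim\bar V_w+o$, that the image of $A_w$ has codimension $o$ in $\ker a_{\bar V_w}$, and that the image of $B_w$ in $\coker a_{\bar V_w}$ has dimension $o$.

Write $\bar c=\sum_{i=1}^t\lambda_ix_i$ in a basis of $\fc$. Let $w$ be large, $n\ge w$, and $h=\exp(p^n\gamma)$. Then $h\in U$ acts trivially on $V_w$. By the Campbell--Hausdorff formula,
\[
hgh^{-1}g^{-1}=\exp(p^n\gamma)\exp(-p^ng\gamma)
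\]
lies in $U_n$ and has class $c(g)$ modulo $p\fl$. Therefore $hah^{-1}-a$ raises the filtration on $X$ by $p^n$, and the resulting operator on $\bar V_w$ is $\sum_ix_i^{(n)}\partial_{\lambda_i}a$. For $v\in\ker a_X$ we have
\[
h^{-1}(hah^{-1}-a)v=a(h^{-1}v).
\]
So the operator induced on $V_w$ maps $A_w$ into $B_w$. The $x_i^{(n)}$ commute with $H'$ on $\bar V_w$, hence act on $\coker a_{\bar V_w}$, and we conclude that
\[
\sum_ix_i^{(n)}\delta_{\lambda_i}\quad\text{has rank }o\qquad(n=w,\dots,w+t-1).
\]

By Cramer's rule $\Delta\delta_{\lambda_i}$ has rank $o$, where $\Delta=\det\bigl((x_i^{(w)})^{p^{j-1}}\bigr)_{1\le i,j\le t}$. This Moore determinant is a product of operators $x^{(w)}$, one for each line in $\fc$. By (b), its cokernel on $\coker a_{\bar V_w}$ has dimension $o$, and hence so does its kernel. Thus every $\delta_{\lambda_i}$ has rank $o$.
\end{proof}

\subsection{Reduction to permutation modules}
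Write $\Theta(H')$ for $\Theta_\cD(k)$ when $\cD$ consists of all diffuse sequences of $H'$-modules, and put $\Theta=\Theta(H)$. Our aim is to prove $\Theta\le\rank P$. We first show:

\smallskip
\emph{Every open $H'$ has a subgroup $H''$ of index $p$ with $\Theta(H'')\ge\Theta(H')$.}
\smallskip

Since $X\otimes k[H'/H'']$ is induced from $X|_{H''}$, it suffices to check the hypothesis of Lemma \ref{descent}, with $\Phi$ the set of all non-zero homomorphisms. Let $\fl$ be the $\mathbb Z_p$-span of the elements $\gamma-g\gamma$ with $\gamma\in p^i\fh$ and $g\in H'$. It is $H'$-stable, and it is a lattice in $\fg$ because $\fg=[\fg,\fg]$. For large $i$, the group $U=\exp\fl$ is uniform and normal in $H'$.

Given $W$, let $\vartheta$ be the supremum of $\limsup\kappa(X_i)/\dim X_i$ over diffuse sequences. Put $D=\dim\fg$. By a diagonal argument choose $X_w$ with
\[
\kappa(X_w)/\dim X_w\to\vartheta,\qquad \dim X_w/\fm^{Dp^w+w}X_w=o(\dim X_w).
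\]
Every monomial of degree at least $Dp^w$ is divisible by the $p^w$-th power of a variable. So the choice $\fa=\bar\fl$ gives $\dim\bar V_w=o$. Choose an $H'$-stable $\fa$ which is maximal such that $\dim\bar V_w$ is not $o$; then $\fa\ne\bar\fl$. Pass to a subsequence on which $\dim\bar V_w/\dim V_w$ is bounded away from zero.

By the definition of $\fl$ there is a $\gamma$ whose cocycle $c$ has values in $\fl$ and is non-zero in $\bar\fl/\fa$. If some $c(g)$ is not invariant in $\bar\fl/\fa$, replace $\gamma$ by $c(g)$. This process stops because $H'$ acts unipotently on $\bar\fl$, and it yields a $\gamma$ as in Lemma \ref{core}.

Condition (b) holds by the maximality of $\fa$. The modules $\bar V_w$ and $V'_w$ are quotients of $V_w$ and $\fa\otimes V_w$. By \eqref{coinv} their coinvariants have dimension $o$, so (a) holds by the definition of $\vartheta$. The sequence $(\bar V_w)$ is diffuse, and Lemma \ref{core} gives $\Theta_\cD(W\otimes W_\lambda)\ge\Theta_\cD(W)$ for a non-zero $\lambda$, as required.

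\subsection{Shrinking the stabilizer}
For a closed subgroup $S\subset H$, let $\theta(S)$ be the infimum of $\theta(H')$ over open $H'\supset S$. An open subgroup which contains the intersection of a chain of closed subgroups contains a member of the chain. So the condition $\theta(S)\ge\Theta$ passes to intersections of chains. We have just produced an infinite descending chain of open subgroups with $\theta(H')\ge\Theta(H')\ge\Theta$. By Zorn's lemma there is a non-open closed subgroup $S$ which is minimal subject to $\theta(S)\ge\Theta$. We claim that $S=1$.

Suppose not. The Lie algebra $\fs$ of $S$ is neither $0$ nor $\fg$. It is therefore not an ideal, and $S$ acts non-trivially on $\fg/\fs$. Put $\fs_0=\fs\cap\fh$. By scaling, choose $\gamma_0\in\fg$ such that the cocycle $s\mapsto\gamma_0-s\gamma_0\in\fg/\fs$ on $S$ has values in $\fh/\fs_0$ and is non-zero modulo $p$. As $H$ acts trivially on $\fh/p\fh$, the reduction is a homomorphism. Composing it with a suitable linear form gives a non-zero homomorphism $\lambda:S\to\Fp$.

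Fix $i$ with $p^i\gamma_0\in\fh$ and $\exp(p^i\fs_0)\subset S$. For $j\ge i$ put
\[
\fl=p^i\fs_0+p^{i+j}\fh,\qquad U=\exp\fl,\qquad H'=SU,\qquad\gamma=p^{i+j}\gamma_0,
\]
and let $\fa$ be the image of $p^i\fs_0$ in $\bar\fl$. The group $U$ is uniform and normal in $H'$, and $S\cap U=\exp(p^i\fs_0)$. The group $H'$ acts trivially on $\bar\fl/\fa\cong\fh/(\fs_0+p\fh)$. The cocycle of $\gamma$ maps $S$ into $\fl$ and $U$ into $p\fl$. So $\lambda$, extended trivially to $U$, has the form $\ell\circ\bar c$.

Let $\cD$ consist of the sequences of $H'$-modules $X$ such that $\fa$ kills $\gr X=\bigoplus X^l/X^{l+1}$, and every non-zero $x\in\bar\fl/\fa$ has cokernel of dimension $o(\dim X)$ on $\gr X$. Such sequences are diffuse. The sequence $(k[H'/SU_n])_n$ belongs to $\cD$, since its graded modules are the quotients of $\Sym(\bar\fl/\fa\otimes k)$ by the $p^n$-th powers of the variables. Hence $\Theta_\cD(k)\ge\theta(S)\ge\Theta$.

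Given $W$, let $\vartheta$ be the supremum of $\limsup\kappa/\dim$ over $\cD$. Choose $(X_w)\in\cD$ attaining it as a limit, and such that $p^w\dim(\gr X_w/x\gr X_w)=o(\dim X_w)$ for all non-zero $x\in\bar\fl/\fa$. We check the hypotheses of Lemma \ref{core}.
\begin{itemize}
\item If $u\in U$ has class in $\fa$, then $u-1$ raises the filtration of $X_w$ by $2$. Thus $V'_w=0$.
\item The module $V_w$ has a filtration with $w$ pieces $\gr X_w$, on which $x^{(w)}$ acts by $x^{p^w}$. This gives (b).
\item The module $\gr V_w$ is killed by $\fa$, and the cokernel of $x$ on it has dimension at most $\dim X_w+2w\dim(\gr X_w/x\gr X_w)$. So $(V_w)\in\cD$, which gives (a).
\end{itemize}
Lemmas \ref{core} and \ref{descent}, with $\Phi=\{\lambda\}$, and \eqref{mono} now give
\[
\theta(S'U)\ge\Theta_\cD(k[H'/S'U])\ge\Theta,\qquad S'=\ker(\lambda|_S).
\]
As $j\to\infty$ the groups $S'U$ decrease to $S'$. Thus $\theta(S')\ge\Theta$, contradicting minimality.

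\subsection{Conclusion}
We have shown $\Theta\le\theta(H^{p^n})$ for all $n$. The module $P$ has a free submodule of the same rank with torsion quotient. The graded module of that quotient is killed by a non-zero polynomial, so its $H^{p^n}$-coinvariants have dimension $O(p^{n(D-1)})$. Hence $\Theta\le\rank P$.

Given $\varepsilon$, there is therefore $\eta>0$ such that $\theta(X)\le\rank P+\varepsilon$ whenever $\dim X_H\le\eta\dim X$. The inequality of Theorem \ref{D} follows with $C=\theta(H)/\eta$.

Finally, let $J\ne0$ be a two-sided ideal and $\fm$ the augmentation ideal of $k\br H$. Take $P=k\br H/J$, which has rank $0$, and $X=P/\fm^nP$. Then $\Hom_H(P,X)=X$ and $\dim X_H\le1$. So $\dim X$ is bounded independently of $n$, and $P$ is finite-dimensional.\qed

\section{Preliminaries on representations of $G$}

From now on $k$ is finite. The $\Qp$-Lie algebra $\mathfrak{sl}_2(F)$ of $G$ is simple. For an admissible representation $Q$ of $I$, with dual $Q^\vee$, put
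\[
\rk Q=\rank_{k\br H}(Q^\vee)/[I:HZ],
\]
where $H\subset I$ is any uniform open subgroup. This is additive in exact sequences.

\begin{lem}\label{homs}
Let $\Gamma$ be $K$, $I$ or $N$, let $Q$ be an admissible representation of $\Gamma$, and let $\varepsilon>0$. There is $C$ such that, for all finite-dimensional representations $X$ of $\Gamma$,
\[
\dim\Hom_\Gamma(X,Q)\le\Bigl(\frac{\rk Q}{[\Gamma:I]}+\varepsilon\Bigr)\dim X+C\dim X^{I_1}.
\]
If $Q$ is injective, the opposite inequality holds with $-\varepsilon$ and $-C$.
\end{lem}

\begin{proof}
Take $H$ uniform, open and normal in $\Gamma$, contained in $I_1$. Let $\mathbb D$ be the skew field of fractions of $k\br H$. Let $R$ be the quotient of $k\br\Gamma$ on which $Z$ acts by $\zeta^{-1}$. We claim that its ring of fractions
\[
R_{\mathbb D}=\bigoplus_{g\in\Gamma/HZ}\mathbb Dg
\]
is simple.

Each $\mathbb Dg$ is a simple $\mathbb D$-bimodule, isomorphic to $\mathbb D$ exactly when $g$ acts on $\mathbb D$ by an inner automorphism. An ideal is the sum of its isotypic components, so a non-zero ideal meets the sum of the $\mathbb Dg$ with $g$ inner. Since $\gr k\br H$ is commutative, such $g$ lie in the kernel of the action of $\Gamma$ on $H/H^p$. This kernel is $Z\times\Gamma'$ with $\Gamma'$ pro-$p$, because the adjoint action of $\PGL_2(F)$ is faithful. For the same reason $\Gamma'$ has no non-trivial finite normal subgroup. Hence $k\br{\Gamma'}$ is prime \cite[Thm.~A]{AB2}, and its ring of fractions is simple. This proves the claim.

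It follows that some power $(Q^\vee)^{\oplus s}$ contains a free $R$-module of rank $s\rk Q/[\Gamma:I]$ whose quotient is $k\br H$-torsion. Now $\Hom_\Gamma(X,Q)=\Hom_R(Q^\vee,X^\vee)$ and $\dim X^H\le[I_1:H]\dim X^{I_1}$. Theorem \ref{D}, applied to the torsion quotient, gives the upper bound. If $Q$ is injective, apply the upper bound to a complement of $Q^\vee$ in a free $R$-module.
\end{proof}

We recall a consequence of the classification of Barthel and Livn\'e \cite{BL}. For each irreducible $\bar k$-representation $\sigma$ of $K$, a Hecke operator $T$ acts on $\Hom_K(\sigma,V\otimes\bar k)$. If $v$ spans $\sigma^{I_1}$, then $(Tf)(v)$ is a fixed linear combination of $K$-translates of $\Pi f(v)$. An admissible $V$ has supersingular socle if and only if $T$ is nilpotent for every $\sigma$. In particular:
\begin{equation}\label{open}
\text{if $V$ has supersingular socle and $\psi$ fixes $V[1]$, then so has $V_\psi$.}
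\end{equation}

\begin{lem}\label{exist}
Every admissible representation of $G$ embeds in a $K$-injective one. There is a non-zero $K$-injective representation which has supersingular socle and is also injective over $N$.
\end{lem}

\begin{proof}
This is a variant of the constructions in \cite{Pa04,BP,Pa14}. Let $\Omega_0$ be an admissible injective representation of $K$. Let $V\subset\Omega_0$ be an $I$-stable subspace on which the action of $I$ is extended to $N$.

An admissible injective representation of $I$ is determined by its $I_1$-invariants. For a character $\chi$ of $I$, the representations $\Ind_I^K\chi$ and $\Ind_I^K\chi^\Pi$ have the same composition factors, so $\chi$ and $\chi^\Pi$ have the same multiplicity in $\Omega_0^{I_1}\otimes\bar k$. Thus $\Omega_0|_I$ is isomorphic to its $\Pi$-conjugate. Split off injective envelopes of $V$ on both sides and match the complements. This extends $\Pi|_V$ to a linear bijection $\phi$ of $\Omega_0$ with $\phi g=(\Pi g\Pi^{-1})\phi$ for $g\in I$. The formula
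\[
\Pi(v,v')=(\phi^{-1}v',\phi v)
\]
makes $\Omega=\Omega_0\oplus\Omega_0$ a $K$-injective representation of $G$, and $\Omega|_N\cong\Ind_I^N\Omega_0$ is injective.

If $V$ is an admissible representation of $G$, take for $\Omega_0$ an injective envelope of $V|_K$. The diagonal map embeds $V$ in $\Omega$.

For the second assertion, let $\sigma,\sigma'$ be the trivial and Steinberg representations if $\zeta=1$. Otherwise let them be the socles of $\Ind_I^K(\zeta\otimes1)$ and $\Ind_I^K(1\otimes\zeta)$. They are absolutely irreducible and non-isomorphic, and their $I_1$-invariants are lines with $\Pi$-conjugate characters. Let $V$ be the sum of these lines, interchanged by $\Pi$, and let $\Omega_0$ be an injective envelope of $\sigma\oplus\sigma'$. For $f:\sigma\to\Omega$, the vector $(Tf)(v)$ lies in both the $\sigma$-isotypic and the $\sigma'$-isotypic part of the $K$-socle. So $T=0$, and likewise for $\sigma'$.
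\end{proof}

\section{An Euler characteristic}\label{s:euler}

\subsection{Two filtrations}
Let $K_i$ be the image in $G$ of $1+\varpi^iM_2(\cO)$. Fix a large $m$, and put $H=K_m$ and $\Lambda=k\br H$, with maximal ideal $\fm$. Let $e_F$ be the ramification index, and put $\rho=p^{1/e_F}$, so that $\rho^d=q$.

The group $H$ is uniform, with an ordered basis consisting of the matrices
\[
\begin{pmatrix}1&0\\c&1\end{pmatrix},\quad\begin{pmatrix}1+c&0\\0&1\end{pmatrix},\quad\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad c=\varpi^{m+j}[u].
\]
Here $0\le j<e_F$, and $u$ runs over an $\Fp$-basis of $\Fq$. Subtracting $1$ gives \emph{variables} $y_i,h_i,z_i\in\Lambda$ $(1\le i\le d)$ respectively; we call $j$ their depth. The ordered monomials in the variables form a topological basis of $\Lambda$.

Commutators of variables lie in a power of $\fm$ which tends to infinity with $m$. So for large $m$, any assignment of weights in $[p^{-2},p^2]$ to the variables defines a ring filtration with graded ring $S=k[y,h,z]$. We use two such weights:
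\[
\begin{array}{c|ccc}
\text{depth }j&y&h&z\\\hline
\deg&\rho^j&\rho^j&\rho^j\\
\deg'&\rho^{j-1}&\rho^j&\rho^{j+1}
\end{array}
\]
The filtration $\ff$ defined by $\deg$ is the smallest ring filtration in which $g-1$ has weight at least $\rho^j$ for all $g\in K_{m+j}$. The filtration $\ff'$ defined by $\deg'$ has the same description with the groups $H\cap\Pi K_{m+j}\Pi^{-1}$. Thus $\ff$ is $K$-invariant, $\ff'$ is $I$-invariant, and both are invariant under $g\mapsto g^{-1}$. The group $K$ acts on the variables of each depth in $S$ through the adjoint action on $\mathfrak{pgl}_2(\Fq)$.

For an admissible representation $\pi$ of $G$, let $\pi_L$ be the subspace killed by $\ff^{>L}$. It is $K$-stable and dual to $\pi^\vee/\ff^{>L}\pi^\vee$. Put
\[
\pi_L^\circ=\pi_L\cap\Pi\pi_L,\qquad \chi_L(\pi)=\frac{\dim\pi_L}{q+1}-\frac{\dim\pi_L^\circ}{2}.
\]
Limits in $L$ are taken over the integers.

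\begin{thm}\label{euler}
Assume $d\ge2$. Let $\pi$ be irreducible and admissible with supersingular socle, and put $n=\Dim\pi$. Then $n\ge1$ and $\liminf_{L}\chi_L(\pi)/L^n<0$.
\end{thm}

\subsection{Standard monomials}
Let $M=\Lambda^r/J$, filtered by the $\ff^{>L}M$. Then $\Dim M$ is the Krull dimension of $\gr M$; call it $n$. Order the monomials of $\Lambda^r$ first by $\deg$, then by the degree of the $z$-part, then by the degree of the $h$-part, and finally lexicographically and by position. Let $\ini(J)$ be the monomial submodule of $S^r$ spanned by the least monomials of the elements of $J$. Let $\cS$ be the set of monomials outside $\ini(J)$. It is closed under taking divisors, and it is a topological basis of $M$.

An element $v\in M^\vee$ is a finitely supported function on monomials. Let $\lead v$ be the largest monomial in its support. Then $\cS=\{\lead v:v\ne0\}$, and the dimension of a subspace of $M^\vee$ is the number of its leading monomials.

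We write monomials additively. The set $\cS$ is a finite disjoint union of cones $\mu_0+\mathbb N^\tau$, where $\tau$ is a set of at most $n$ variables. Those with $|\tau|=n$ are the \emph{top cones}. The number of top cones with a given $\tau$ is the multiplicity of $S^r/\ini(J)$ along the corresponding coordinate subspace. Let $\vol(\tau)$ be the volume of $\{\xi\in\mathbb R_{\ge0}^\tau:\deg\xi\le1\}$. Then
\begin{equation}\label{hilb}
\dim M/\ff^{>L}M=e(M)L^n+O(L^{n-1}),\qquad e(M)=\sum_{\text{top cones}}\vol(\tau).
\end{equation}
Define $e'(M)$ in the same way from $\ff'$. Two good filtrations differ by a bounded shift, so $e$ and $e'$ are additive on modules of dimension at most $n$, if we let them vanish in smaller dimension.

Since $\lead v$ lies in the support of $v$,
\begin{equation}\label{upper}
\dim M/\ff'^{>L}M\le\#\{\mu\in\cS:\deg'\mu\le L\},
\end{equation}
and the same holds for any other weight. A cone contains at most $d$ of the variables $y_i$, so $e'\le qe$. By symmetry,
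\begin{equation}\label{ratio}
q^{-1}e(M)\le e'(M)\le qe(M).
\end{equation}

All this applies equally to $H^\circ=H\cap\Pi H\Pi^{-1}$, whose variables are obtained by raising the $y_i$ of depth $0$ to the $p$-th power. For either weight, $S$ is finite free over $\gr k\br{H^\circ}$. So restriction to $H^\circ$ changes the two filtrations of $M$ only by bounded shifts, and does not change $e$ or $e'$. The element $\Pi$ normalizes $H^\circ$ and interchanges its two filtrations. Hence, if $M=\pi^\vee$ for an admissible representation $\pi$ of $G$, then $e(M)=e'(M)$ and, for some $C$,
\begin{equation}\label{shift}
\Pi\pi_{L-C}\subset(M/\ff'^{>L}M)^\vee\subset\Pi\pi_{L+C}.
\end{equation}

\subsection{A connectedness lemma}
Modules here are finitely generated. Call $M$ \emph{pure} if all its non-zero submodules have dimension $n$, and \emph{small} if $\Dim M\le n-2$. Call a pure module $M$ \emph{closed} if $\Ext^1_\Lambda(T,M)=0$ for all small $T$. The \emph{components} of $M$ are the $n$-dimensional irreducible components of the support of $\gr M$.

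We use the following facts on filtered Auslander regular rings \cite[App.~IV]{Bj}. The first non-zero $\Ext^i_\Lambda(M,\Lambda)$ occurs at $i=3d-\Dim M$. A pure module embeds in its bidual $\Ext^c(\Ext^c(M,\Lambda),\Lambda)$, where $c=3d-n$. For integral weights, a pure module has a good filtration whose graded module is pure.

If $M\subset M_1$ are pure with small quotient, they have the same bidual, which is noetherian. So a pure $M$ has a maximal such extension $\widehat M$. It is closed: an extension of a small module by $\widehat M$, divided by its largest submodule of dimension less than $n$, must equal $\widehat M$. By Shapiro's lemma, $\widehat M$ remains closed over open subgroups.

The next lemma is an analogue of the connectedness theorems of Grothendieck and Hartshorne.

\begin{lem}\label{split}
Let $M$ be closed and indecomposable. Then its components cannot be divided into two non-empty classes whose unions $Z_1,Z_2$ satisfy $\dim Z_1\cap Z_2\le n-2$.
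\end{lem}

\begin{proof}
We first make the weights integral. Choose finitely many elements of $J$ whose symbols form a Gr\"obner basis of $\gr J$. There are rational weights near $\deg$ for which these elements have the same symbols, because this imposes rational linear equations and open conditions. The new $\gr J$ contains the old one. With the same rule for breaking ties, the new $\cS$ is contained in the old one. Both are topological bases of $M$, so they are equal, and $\gr J$ is unchanged. After scaling, we may assume that the weights are positive integers.

Suppose $Z_1,Z_2$ exist. Choose a good filtration with $\gr M$ pure; its support is $Z_1\cup Z_2$. Let $\tilde\Lambda$ and $\tilde M$ be the Rees ring and module, with parameter $t$. Commutators in $\tilde\Lambda$ are divisible by $t$. So for $p^i\ge w$, the $p^i$-th powers of the variables are central in $\tilde\Lambda/t^w$. Through them, $\tilde M/t^w$ is a coherent sheaf on a space homeomorphic to $\Spec S$.

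Let $M_w$ be its module of sections over the complement of $Z_1\cap Z_2$. This graded $\tilde\Lambda$-module does not depend on $i$. It splits canonically into two parts, supported on $Z_1$ and $Z_2$. There are exact sequences
\[
0\to M_{w-1}\xrightarrow{\,t\,}M_w\to M_1.
\]
All associated primes of $\gr M$ have dimension $n$, and we removed a set of dimension at most $n-2$. Hence $\gr M\subset M_1$, and $M_1$ is a finitely generated pure $S$-module, by Grothendieck's finiteness theorem \cite[5.11.1]{EGA}.

The graded inverse limit of the $M_w$ is therefore the Rees module of a separated filtered $\Lambda$-module $M'$, with $\gr M\subset\gr M'\subset M_1$. As $\Lambda$ is complete, $M'$ is finitely generated. It is pure and contains $M$. The quotient $M'/M$ is small, since its graded module is supported on $Z_1\cap Z_2$. As $M$ is closed, $M'=M$. But $M'$ is a direct sum of two modules with supports $Z_1$ and $Z_2$, a contradiction.
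\end{proof}

\subsection{Proof of Theorem \ref{euler}}
Finite-dimensional irreducible $\bar k$-representations of $G$ are characters, so $n\ge1$. Put $M=\pi^\vee$. Its largest submodule of dimension less than $n$ does not depend on the choice of open subgroup. It is therefore $G$-stable, so $M$ is pure.

Assume that $\liminf\chi_L(\pi)/L^n\ge0$. We shall show that $\pi$ is a quotient of a parabolically induced representation. Call a top cone, or its coordinate subspace, \emph{special} if $\tau$ contains every $y_i$ and no $z_i$.

\medskip
\noindent\textbf{Step 1: the special cones contribute at least $e(M)/(q+1)$ to $e(M)$.}

For $\mu\in\cS$, let $\delta(\mu)$ be the least $b$ such that $\mu$ is a leading monomial of $\Pi\pi_b$. Then
\[
\dim(\pi_a\cap\Pi\pi_b)=\#\{\mu\in\cS:\deg\mu\le a,\ \delta(\mu)\le b\}.
\]
The left side is symmetric in $a$ and $b$, so the multiset of pairs $(\deg\mu,\delta(\mu))$ is symmetric. Consequently
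\begin{equation}\label{AB}
\begin{aligned}
A&:=\#\{\mu:\delta(\mu)\le L<\deg\mu\}=\dim\pi_L-\dim\pi_L^\circ,\\
B&:=\#\{\mu:\delta(\mu)<\deg\mu\le L\}\le\tfrac12\dim\pi^\circ_L.
\end{aligned}
\end{equation}

Suppose $\lead v=\mu+\nu$. Composing $v$ with multiplication by the monomial $\nu$ gives an element with leading monomial $\mu$, and lowers the largest $\deg'$ on the support by at least $\deg'\nu$. With \eqref{shift}, this gives
\begin{equation}\label{delta}
\delta(\mu)\ge\deg'\mu-O(1),\qquad\delta(\mu+\nu)\ge\delta(\mu)+\deg'\nu-O(1).
\end{equation}
Also $\cT=\{\mu:\delta(\mu)\le L\}$ is closed under taking divisors, since $\Pi\pi_L$ is $H$-stable.

Fix a top cone $\mu_0+\mathbb N^\tau$ containing $a$ of the variables $y_i$. Put
\[
\tilde\cT=\{\xi\in\mathbb R_{\ge0}^\tau:\ \mu_0+\lfloor\xi\rfloor\in\cT,\ \deg'\xi\le L\}.
\]
This set is closed under decreasing coordinates. The contribution of the cone to $A$ is at most the volume of $\tilde\cT\cap\{\deg>L\}$, plus $O(L^{n-1})$. If $a=0$, this volume is zero.

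If $a\ge1$, write $\xi=(r\omega,\eta)$, where $\omega$ is a vector in the $y$-coordinates with $\deg\omega=1$, and $\eta$ comprises the other coordinates. Lebesgue measure is $d(r^a)\,d\omega\,d\eta$ for a suitable measure $d\omega$. On the ray with fixed $(\omega,\eta)$, let $r_0$ be the supremum of $r$ on $\tilde\cT$, and put $r_1=L-\deg\eta$. We keep only the rays which meet $\tilde\cT$ and have $r_0>r_1$.

Let $\eta_z$ be the $z$-part of $\eta$. The condition $\deg'\le L$ gives $r_0\le\rho\bigl(r_1-(\rho-1)\deg\eta_z\bigr)$. So we can write
\begin{equation}\label{s}
r_0=r_1\bigl(1+(\rho-1)s\bigr),\qquad 0<s\le1-\rho\deg\eta_z/r_1.
\end{equation}
For $r\le r_1$ and $\mu=\mu_0+\lfloor(r\omega,\eta)\rfloor$, we have $\deg\mu=L-(r_1-r)+O(1)$. By \eqref{delta}, $\delta(\mu)\le L-(r_0-r)/\rho+O(1)$. Hence
\[
\deg\mu-\delta(\mu)\ge(1-\rho^{-1})\bigl(r-(1-s)r_1\bigr)-O(1).
\]
Thus $\mu$ is counted by $B$ whenever $(1-s)r_1+C\le r\le r_1-C$, for a suitable constant $C$.

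Let $\int$ denote integration over the retained rays, summed over the top cones, and put
\[
\alpha=\int r_1^a\bigl((1+(\rho-1)s)^a-1\bigr),\qquad\beta=\int r_1^a\bigl(1-(1-s)^a\bigr).
\]
We have shown that $A\le\alpha+O(L^{n-1})$ and $\beta\le B+O(L^{n-1})$. Moreover $(q-1)\beta-\alpha=\int r_1^ag_a(s)$, where
\[
g_a(s)=(q-1)\bigl(1-(1-s)^a\bigr)-\bigl(1+(\rho-1)s\bigr)^a+1.
\]
The function $g_a$ is concave, strictly so if $a\ge2$. It satisfies $g_a(0)=0$ and $g_a(1)=\rho^d-\rho^a$. \emph{Since $d\ge2$}, it is positive on $(0,1]$, except at $s=1$ when $a=d$.

By \eqref{AB}, $(q+1)\chi_L(\pi)=A-\frac{q-1}2\dim\pi_L^\circ$. Our assumption therefore gives, up to errors $o(L^n)$,
\[
\tfrac{q-1}2\dim\pi_L^\circ\le A\le\alpha\le(q-1)\beta\le(q-1)B\le\tfrac{q-1}2\dim\pi_L^\circ.
\]
It follows that $\beta=e(M)L^n/(q+1)+o(L^n)$ and $\int r_1^ag_a(s)=o(L^n)$.

Consider a non-special cone, and fix $\varepsilon>0$. The rays with $s\le\varepsilon$ contribute $O(\varepsilon L^n)$ to $\beta$. Those with $\varepsilon\le s\le1-\varepsilon$ contribute $o(L^n)$. If $a<d$, so do those with $s\ge1-\varepsilon$. If $a=d$, the cone contains some $z_i$, and by \eqref{s} the rays with $s\ge1-\varepsilon$ have $\deg\eta_z\le\varepsilon L$; they contribute $O(\varepsilon L^n)$. So the non-special cones contribute $o(L^n)$ to $\beta$. A special cone contributes at most $\vol(\tau)L^n$. This proves Step 1.

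\medskip
\noindent\textbf{Step 2: the components fall into $q+1$ classes which meet in codimension at least $2$.}

For a component $V$ of $M$, let $\ini(V)$ be defined by the initial ideal of its prime ideal. Passing to initial ideals and submodules is a flat degeneration under a one-parameter group. So $\ini(V)$ is equidimensional of dimension $n$, and the top cycle of $S^r/\ini(J)$ is the sum of the cycles $\ini(V)$, taken with the multiplicities of the $V$ in $\gr M$.

Let $\Sigma$ be the set of components $V$ such that $\ini(V)$ contains a special coordinate subspace. Put $\mathcal P=\{z=0\}\subset\Spec S$; it is $I$-stable. By our choice of order, the $z$-free standard monomials of $V$ are the standard monomials of $V\cap\mathcal P$. So for $V\in\Sigma$ we have $\dim V\cap\mathcal P=n$, that is, $V\subset\mathcal P$.

Let $g\in K\smallsetminus I$. In $\mathfrak{pgl}_2(\Fq)$, the $g$-conjugate of the upper nilpotent line projects isomorphically onto the lower one. So the ideal of $\mathcal P\cap g\mathcal P$ contains, for each $i$, a homogeneous linear form $y_i+\ell_i(h)$. Its initial term is $y_i$. Hence
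\begin{equation}\label{meet}
\ini(V\cap g\mathcal P)\subset\ini(V)\cap\{y=0\}\qquad(V\in\Sigma).
\end{equation}
In particular $V\not\subset g\mathcal P$. The sets $g\Sigma$, for $g$ in a set of representatives of $K/I$, are therefore disjoint.

The group $K$ preserves the filtration of $M$. So by Step 1, each of these $q+1$ sets accounts for at least $e(M)/(q+1)$ of $e(M)$. Equality must hold throughout. Thus the $g\Sigma$ partition the components, $\Sigma$ is the $I$-stable set of components contained in $\mathcal P$, and for $V\in\Sigma$ \emph{every} irreducible component of $\ini(V)$ is special. By \eqref{meet}, components in different classes meet in dimension at most $n-d\le n-2$.

\medskip
\noindent\textbf{Step 3: a decomposition of $\widehat M$.}

Each $g\in G$ acts on $M$ semilinearly with respect to conjugation between two open subgroups. As $\widehat M$ is closed, this map extends uniquely to $\widehat M$. So $\hat\pi=\widehat M^\vee$ is an admissible representation of $G$ which surjects onto $\pi$.

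The modules $M$ and $\widehat M$ have the same components, with the same multiplicities. By Step 2 and Lemma \ref{split},
\[
\widehat M=\bigoplus_{g\in K/I}M_g,
\]
where $M_g$ has components $g\Sigma$. By purity, $M_g$ is the largest submodule with components in $g\Sigma$, so $M_g=gM_1$. Put $M^+=M_1$, and let $M^-$ be the sum of the other $M_g$. Then $e(M^+)=e(M)/(q+1)$ and $e(M^-)=qe(M)/(q+1)$.

The element $w_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ interchanges $y$ and $z$, and all top cones of $M^+$ are special. Apply \eqref{upper} to $M^+$ and the $w_0$-conjugate of $\deg'$. This gives $e'(M_{w_0})\le e(M_{w_0})/q$. Since $\ff'$ is $I$-invariant, $e'(M^-)\le e(M^-)/q$. Together with \eqref{ratio} and $e'(M)=e(M)$, we obtain
\[
e'(M^+)=qe(M^+),\qquad e(M^-)=qe'(M^-).
\]
By \eqref{ratio} and additivity, these equalities pass to subquotients over $H^\circ$. By purity, $M^+$ and $M^-$ are then the largest $k\br{H^\circ}$-submodules of $\widehat M$ satisfying them. As $\Pi$ interchanges $e$ and $e'$, it interchanges $M^+$ and $M^-$.

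\medskip
\noindent\textbf{Step 4: $\hat\pi$ is parabolically induced.}

Dually, we have an $I$-stable subspace $\pi^+$ with
\[
\hat\pi=\bigoplus_{g\in K/I}g\pi^+,\qquad\Pi\pi^+=\bigoplus_{g\in K/I,\ g\ne1}g\pi^+.
\]
The $I$-stable residue disc $\mathcal U\subset\mathbb P^1(F)$ satisfies the same relations, with disjoint unions. Assign $g\pi^+$ to the disc $g\mathcal U$, for $g\in G$. This is compatible with subdivision and with complements of discs. It therefore makes $\hat\pi$ a $G$-equivariant module over the locally constant functions on $\mathbb P^1(F)$. Equivalently, $\hat\pi$ is the space of sections of an equivariant sheaf. Thus $\hat\pi\cong\Ind_{\mathbf B}^G\sigma$, where $\mathbf B$ is the upper Borel subgroup and the stalk $\sigma$ is a smooth representation of $\mathbf B$.

The spaces $\sigma_i=\sigma^{\mathbf B\cap K_i}$ are finite-dimensional, because $\hat\pi$ is admissible. For $t=\mathrm{diag}(\varpi,1)$ we have $t\sigma_i\supset\sigma_i$, hence equality. So $\sigma_i$ is fixed by the whole unipotent radical and is stable under the diagonal torus. Therefore $\hat\pi\otimes\bar k$ is a union of successive extensions of principal series. Its quotient $\pi\otimes\bar k$ has no supersingular subrepresentation, a contradiction.\qed

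\section{Random gluing}\label{s:random}

Let $E=E^1\oplus E^2$ be a sum of two $K$-injective representations of $G$, where $E^1$ may be zero. Fix $j_0\ge1$. Let $\cA$ be the profinite group of $I$-automorphisms of $E$ which fix $E^1+E[j_0]$ pointwise, with its Haar probability measure.

Let $k'/k$ be a finite extension, and assume that $k'=k$ or $E^1=0$. Call a subspace of $E\otimes k'$ \emph{independent} if the sum of its conjugates, indexed by $\mathrm{Gal}(k'/k)$, is direct. This is automatic when $k'=k$. Fix an integer $C_0$ such that $V_L\subset V[C_0L]$ for all admissible $V$ and all $L\ge1$.

\begin{prop}\label{random}
For almost every $\psi\in\cA$, every proper independent subrepresentation $\pi\subset E_\psi\otimes k'$ with $n=\Dim\pi\ge1$ satisfies
\[
\liminf_{L}\ L^{-n}\bigl(\chi_L(\pi)+\dim E^1[C_0L]\bigr)\ge0.
\]
\end{prop}

\begin{proof}
We omit $\otimes k'$ and take dimensions over $k'$. The elements of $\cA$ remain defined over $k$. A \emph{pair} $(\psi,\pi)$ consists of $\psi\in\cA$ and a proper independent subrepresentation of $E_\psi$. For a pair, put $Q=E/\pi$ and $J=Q^\vee\subset E^\vee$, with the filtration induced by $\ff$.

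Fix a pair which violates the conclusion. For some rational $c>0$, it satisfies
\begin{equation}\label{bad}
\chi_L(\pi)+\dim E^1[C_0L]\le-cL^n
\end{equation}
for infinitely many $L$. If $E^1\ne0$, this forces $n=3d$. Since $E^\vee$ is free over $\Lambda$ and $J\neq0$, we have $r:=\rk Q>0$.

For an integer $j_1$, the \emph{neighbourhood} of $(\psi,\pi)$ is the set of pairs $(\psi',\pi')$ with
\[
\psi'|_{E[j_1]}=\psi|_{E[j_1]},\qquad\pi'[j_1]=\pi[j_1],\qquad\gr J'=\gr J.
\]
As the pair and $j_1$ vary, only countably many neighbourhoods occur. We shall choose $j_1$ with the following property: for large $L$, the set of $\psi'$ belonging to a pair in the neighbourhood which satisfies \eqref{bad} at $L$ has outer measure at most $|k'|^{-rcL^n/2}$. The Borel--Cantelli lemma, applied to countably many neighbourhoods and values of $c$, then proves the proposition.

Let $\varepsilon>0$, and let $w$ be a positive integer. Call an error \emph{negligible} if, for large $L$, it is at most $(C\varepsilon+C_\varepsilon/w)L^n$. Here $C$ depends only on the fixed pair, and $C_\varepsilon$ only on that pair and $\varepsilon$.

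\medskip
\noindent\textbf{Choice of $j_1$.}
Choose $g_1,\dots,g_s\in J$ whose symbols, of degrees $a_i$, generate $\gr J$. Choose $b\ge\max a_i+w$ with $\ff^{>b-a_i}\subset\fm^w$ for all $i$. Choose $j_1\ge w$ with $E_b\subset E[j_1]$.

For a pair in the neighbourhood, $J'$ contains elements $g_i'\equiv g_i$ modulo $\ff^{>b}E^\vee$. Their symbols generate $\gr J'$, so
\[
J'\cap\ff^{>a}E^\vee=\sum_i\ff^{>a-a_i}g'_i\qquad\text{for all }a.
\]
Modulo $\ff^{>a+w}E^\vee$ this does not depend on the pair, and for $a=b$ it lies in $\fm^wJ'$. Dualizing, we obtain two facts.
\begin{enumerate}
\item[(i)] The subspaces $\pi'_{a+w}/\pi'_a\subset E_{a+w}/E_a$ do not depend on the pair.
\item[(ii)] The $\fm^w$-torsion of $Q'$ lies in $E_b/\pi_b$. So it does not depend on the pair as a representation of $K$, and $Q'[w]$ does not depend on the pair as a representation of $N$.
\end{enumerate}
Also $\pi'[w]=\pi[w]$. We may therefore apply Lemma \ref{homs} below with the constants of the fixed representations $E$, $\pi$ and $Q$.

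\medskip
\noindent\textbf{Counting the spaces $\pi'_L$.}
Cut $\pi'_L$ into layers $X=\pi'_{a+w}/\pi'_a$, with $a=L-w,L-2w,\dots$. Each layer is killed by $\fm^w$. Since $\fm\ff^{>a}\supset\ff^{>a+p}$ for $a\ge0$, formula \eqref{hilb} gives $\dim X^H=O(L^{n-1})$, with a constant independent of $w$.

Given $\pi'_a$, by (i) the space $\pi'_{a+w}$ is determined by a $K$-equivariant lifting of $X$ to $E_{a+w}/\pi'_a$. Two liftings differ by an element of
\[
\Hom_K(X,E_a/\pi'_a)\subset\Hom_K(X,Q').
\]
By (ii) and Lemma \ref{homs}, the number of possibilities for $\pi'_L$ is at most $|k'|$ raised to the power
\begin{equation}\label{count}
\frac r{q+1}\dim\pi_L+\text{negligible}.
\end{equation}
They all have the same dimension as $\pi_L$.

\medskip
\noindent\textbf{The probability of one possibility.}
Fix one possible space $\pi'_L$, and let $\mathcal E\subset\cA$ be the set of $\psi'$ for which it occurs. The subspaces $E_L$ and $\Pi E_L$ are defined by the action of $k\br I$, so $\cA$ preserves them. Hence
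\[
Y:=\pi_L'^{\,\circ}=\pi'_L\cap\Pi E_L
\]
is the same for all $\psi'\in\mathcal E$. It is stable under $\Pi_{\psi'}$.

Let $\cA_j\subset\cA$ be the open normal subgroup fixing $E[j]$ pointwise. Take $j\ge\max(j_0,w)$ and $\psi'\in\mathcal E$, with a corresponding $\pi'$. We bound the proportion of the cosets of $\cA_{j+w}$ in $\cA_j\psi'$ which meet $\mathcal E$.

The group $\cA_j$ consists of all $1+\eta$, where $\eta$ is an $I$-endomorphism of $E$, defined over $k$, which kills $E^1+E[j]$. Indeed, such an $\eta$ maps $E[i]$ into $E[i-j]$, so it is locally nilpotent. The coset of $1+\eta$ is given by the restriction of $\eta$ to $E[j+w]$. Since $j\ge w$,
\[
\Pi_{(1+\eta)\psi'}=\Pi_{\psi'}+\eta\Pi_{\psi'}-\Pi_{\psi'}\eta\qquad\text{on }E[j+w].
\]
Put $Y_j=Y[j+w]/Y[j]$. If the coset of $(1+\eta)\psi'$ meets $\mathcal E$, then $\eta\Pi_{\psi'}-\Pi_{\psi'}\eta$ maps $Y[j+w]$ into $Y\subset\pi'$. In other words, the map $\bar\eta:Y_j\to Q'$ induced by $\eta$ is $N$-equivariant for the action defined by $\psi'$.

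Let $\bar Y_j$ be the image of $Y_j$ in $E/(E^1+E[j])$. Since $E$ is injective over $I$, every element of $\Hom_I(\bar Y_j,E)$ comes from some $\eta$. If $k'\ne k$, one first extends it Galois-equivariantly to the sum of the conjugates of $\bar Y_j=Y_j$. That sum is direct because $\pi'$ is independent, and the extended map descends to $k$.

So $\bar\eta$ is uniformly distributed on a space of dimension $\dim\Hom_I(\bar Y_j,E)-\dim\Hom_I(\bar Y_j,\pi')$. The proportion we want is at most $|k'|^{-s_j}$, where by Lemma \ref{homs}
\begin{align*}
s_j&=\dim\Hom_I(\bar Y_j,E)-\dim\Hom_I(\bar Y_j,\pi')-\dim\Hom_N(Y_j,Q')\\
&\ge r\dim\bar Y_j-\bigl(\tfrac r2+3\varepsilon\bigr)\dim Y_j-C_\varepsilon\bigl(\dim Y_j^{I_1}+\dim\bar Y_j^{I_1}\bigr).
\end{align*}
The lower bound does not depend on $\psi'$.

We have $Y_j^{I_1}=Y[j+1]/Y[j]$. If $E^1=0$, then $\bar Y_j=Y_j$. Otherwise $n=3d$ and $\bar Y_j^{I_1}\subset E^2[j+1]/E^2[j]$. As $Y\subset E[C_0L]$, in both cases
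\[
\sum_j\bigl(\dim Y_j^{I_1}+\dim\bar Y_j^{I_1}\bigr)=O(L^n),
\]
with a constant independent of $w$. Choose a residue class of $j$ modulo $w$ on which this sum is $O(L^n/w)$. Summing over $j\ge\max(j_0,w)$ in that class,
\[
\sum\dim Y_j=\dim Y-O_w(1),\qquad\sum(\dim Y_j-\dim\bar Y_j)\le\dim E^1[C_0L].
\]
Multiplying the proportions, the outer measure of $\mathcal E$ is at most $|k'|$ raised to the power
\begin{equation}\label{prob}
-\frac r2\dim\pi_L'^{\,\circ}+r\dim E^1[C_0L]+\text{negligible}.
\end{equation}

If $\pi'$ satisfies \eqref{bad} at $L$, the sum of \eqref{count} and \eqref{prob} is at most $-rcL^n$ plus a negligible error. Take $\varepsilon$ small and then $w$ large, so that the error is at most $rcL^n/2$. The union bound over the possibilities for $\pi'_L$ gives the required estimate.
\end{proof}

\section{Proofs of Theorems \ref{A}, \ref{B} and \ref{C}}

Assume $d\ge2$.

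\begin{proof}[Proof of Theorem \ref{A}]
Apply Proposition \ref{random} with $E^1=0$ and $E^2=\Omega$, for all finite extensions $k'$. For almost every $\psi$ its conclusion holds for all of them. By \eqref{open}, $\Omega_\psi$ has supersingular socle. Being admissible, it has an irreducible subrepresentation $\pi$. Theorem \ref{euler} and Proposition \ref{random} force $\pi=\Omega_\psi$.

The ring $k'=\End_G(\Omega_\psi)$ is a finite division ring, hence a field. The representation $\Omega_\psi\otimes k'$ is the direct sum of the Galois conjugates of an irreducible subrepresentation. This subrepresentation is independent, so by the same argument it is not proper. Hence $k'=k$, and $\Omega_\psi$ is absolutely irreducible.

Its dual is a non-zero free $\Lambda$-module, so it has dimension $3d$. A suitable $\Omega$ exists by Lemma \ref{exist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
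Embed the given representation in a $K$-injective $E^1$, by Lemma \ref{exist}. Let $\Omega$ be an irreducible $K$-injective representation with supersingular socle, given by Theorem \ref{A}. By Theorem \ref{euler} there is $c>0$ with $\chi_L(\Omega)\le-cL^{3d}$ for infinitely many $L$. Put $E^2=\Omega^{\oplus s}$, with $s$ to be chosen, and use the notation of \S\ref{s:random} with $k'=k$.

For $\psi\in\cA$, the representation $E_\psi$ contains $E^1$. The quotient is $(E^2)_{\bar\psi}$, where $\bar\psi$ is the induced automorphism. The map $\psi\mapsto\bar\psi$ is a continuous surjection onto the group in Theorem \ref{A}, so it preserves Haar measure. We can therefore choose $\psi$ such that $E_\psi/E^1$ is absolutely irreducible and the conclusion of Proposition \ref{random} holds.

Let $\pi\subset E_\psi$ be a subrepresentation not contained in $E^1$. It surjects onto $E_\psi/E^1$. So $\Dim\pi=3d$, and $Q=E_\psi/\pi$ is a quotient of $E^1$. The codimension of $\pi_L^\circ$ in $E_L^\circ$ is at most
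\[
\dim Q_L\le\bigl(e((E^1)^\vee)+o(1)\bigr)L^{3d}.
\]
Hence, for large $L$,
\[
\chi_L(\pi)+\dim E^1[C_0L]\le s\,\chi_L(\Omega)+CL^{3d},
\]
where $C$ depends only on $E^1$. If $sc>C$, Proposition \ref{random} gives $\pi=E_\psi$. So every proper subrepresentation lies in $E^1$, and any vector outside $E^1$ generates $E_\psi$.

Take $s$ so large that also $\rk E^2>\rk E^1$, and let $\phi\in\End_G(E_\psi)$. Comparing ranks, $\phi(E^1)$ is proper, so it lies in $E^1$. After subtracting a scalar, $\phi$ induces zero on $E_\psi/E^1$. Its image then lies in $E^1$, so its kernel has rank greater than $\rk E^1$ and must be all of $E_\psi$. Thus $\End_G(E_\psi)=k$.

For (a), let the diagonal torus act on the locally constant functions $\mathcal C^\infty(1+\varpi\cO,k)$ by translation, through $\mathrm{diag}(a,b)\mapsto a/b$ and the projection $F^\times\to1+\varpi\cO$. Twist by a character extending $\zeta$, and induce from $\mathbf B$ to $G$. The result is admissible of infinite length, and it embeds in a cyclic admissible representation.

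For (b), embed the direct sum of any two admissible representations in some $E$ with $\End_G(E)=k$. An endomorphism of the identity functor acts on $E$ by a scalar, and hence on both representations by the same scalar. Every locally admissible representation is the union of its admissible subrepresentations, so the same scalar acts on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $k$ be the residue field of $\mathbb L$, and take $\zeta=1$. By Lemma \ref{exist} and Theorem \ref{A}, there is an absolutely irreducible admissible $\Omega$ which is injective over both $K$ and $N$; twisting by $\psi$ does not change the isomorphism class of either restriction. We lift it as in \cite{Pa14}.

The module $\Omega^\vee$ lifts to finitely generated projective modules over $\cO_{\mathbb L}\br K$ and over $\cO_{\mathbb L}\br N$. Both lifts are projective over $\cO_{\mathbb L}\br I$, so the identity of $\Omega^\vee$ lifts to an $I$-isomorphism between them. This gives an action of $G=K*_IN$ on a lift $P$. The centre $Z$ has order prime to $p$, so it acts trivially. Then
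\[
\mathcal B=\Hom^{\mathrm{cont}}_{\cO_{\mathbb L}}(P,\mathbb L)
\]
is an admissible unitary Banach representation of $\PGL_2(F)$, whose unit ball reduces to $\Omega$.

The unit ball of a non-zero closed subrepresentation reduces to a non-zero subrepresentation of $\Omega$, hence to $\Omega$. By completeness, the subrepresentation is $\mathcal B$. The same holds after any finite extension of $\mathbb L$, so $\mathcal B$ is absolutely irreducible.

The module $P$ is free over $\cO_{\mathbb L}\br H$, so $\mathcal B|_H\cong\mathcal C(H,\mathbb L)^{\oplus r}$. Through matrix coefficients, this space contains every irreducible algebraic representation of $\mathrm{Res}_{F/\Qp}\PGL_2$ over $\mathbb L$. So infinitely many distinct maximal ideals $\mathfrak z_1,\mathfrak z_2,\dots$ of the centre of the enveloping algebra kill non-zero locally analytic vectors. In particular there is no infinitesimal character. The subspaces of $\mathcal B^{\mathrm{la}}$ killed by $\mathfrak z_1\cdots\mathfrak z_i$ form a strictly increasing chain of closed subrepresentations, so the length is infinite.
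\end{proof}

\end{document}
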